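\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\z}{\mathfrak z}
\newcommand{\fC}{\mathfrak C}
\newcommand{\Cn}{\mathfrak C^{\rm nil}}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\N}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\LS}{{\rm LS}}
\newcommand{\Eis}{{\rm Eis}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\Shv}{{\rm Shv}_{\rm Nilp}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
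\newcommand{\no}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title[Nilpotent commuting varieties]{Cohen--Macaulay structures on nilpotent commuting varieties of semisimple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a complex semisimple Lie algebra. Premet proved that the variety $\Cn(\g)$ of commuting pairs of nilpotent elements of $\g$ is equidimensional. We show that, in all types, it underlies a natural Cohen--Macaulay subscheme of $\g\times\g$. We resolve the coordinate ring of this scheme by the associated graded modules of the Springer $\mathcal D$-modules attached to the exterior powers of the reflection representation. This gives a formula for the multiplicities of its components. The proof uses the geometric Langlands functor for an elliptic curve, and reduces the Cohen--Macaulay property to the fact that the unstable bundles have codimension greater than the rank.
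\end{abstract}
\maketitle

\section{\bf Introduction}

Let $G$ be a complex semisimple group of adjoint type, with Lie algebra $\g$ of dimension $n$ and rank $r$. Let $\langle\,,\rangle$ be the Killing form and $\N\subset\g$ the nilpotent cone. Put
$$\fC=\{(x,y)\in\g\times\g\mid [x,y]=0\},\qquad \Cn(\g)=\fC\cap(\N\times\N).$$
For $e\in\N$ with centraliser $\z(e)$, let $\Lambda(e)$ be the closure of $G\cdot(e,\z(e))$. This is the conormal variety of the orbit of $e$, and it has dimension $n$. Confirming a conjecture of Baranovsky \cite{Bar}, Premet \cite{P} showed that the irreducible components of $\Cn(\g)$ are the varieties $\Lambda(e)$ with $e$ distinguished. Our aim is to show that this equidimensionality comes from a much stronger local property.

The model is Kostant's theorem \cite{Ko} that $\N$ is a complete intersection. By Euler's formula, its equations can be written as $\langle x,z(x)\rangle=0$, where $z$ runs through the gradients of the basic invariants. These gradients commute with $x$. By analogy, let $\cZ$ be the $\CC[\fC]$-module of all morphisms $z\colon\fC\to\g$ such that $z(x,y)$ commutes with $x$ and $y$. Define $\fN(\g)$ to be the closed subscheme of $\fC$ given by
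$$\langle x,z(x,y)\rangle=\langle y,z(x,y)\rangle=0\qquad(z\in\cZ).$$

Let $\ft$ be a Cartan subalgebra and $W$ the Weyl group. For an irreducible $W$-module $E$, let $\IC(E)$ be the simple $\mathcal D$-module on $\g$ given by the Springer correspondence, normalised so that the trivial module corresponds to the regular orbit. We write ${\rm CC}$ for the characteristic cycle.

\medskip

\noindent{\bf Theorem.} {\it For every complex semisimple Lie algebra $\g$, the scheme $\fN(\g)$ is Cohen--Macaulay of pure dimension $\dim\g$, and its underlying variety is $\Cn(\g)$. Its fundamental cycle is
$$[\fN(\g)]=\sum_{i=0}^r(-1)^i\,{\rm CC}\big(\IC(\wedge^i\ft)\big).$$}

\medskip

Premet's theorem over $\CC$ follows, and is not used in the proof. It also follows that $\Cn(\g)$ is connected in codimension one near each of its points. For classical $\g$, we show that $\fN(\g)$ is the special fibre of $\fC\to\fC/\!\!/G$ with its embedded components, if any, removed. In types ${\rm A}_r$, ${\rm B}_2$, ${\rm B}_3$, ${\rm C}_3$, ${\rm C}_4$, ${\rm D}_4$, ${\rm D}_5$ and ${\rm G}_2$ it is reduced, so that the variety $\Cn(\g)$ itself is Cohen--Macaulay. Nilpotents do occur in general: for $\mathfrak{so}(9)$ both $\fN(\g)$ and the special fibre are nonreduced along a component.

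The closest earlier results are the following. Haiman \cite{Ha} proved that the punctual Hilbert scheme of the plane is Cohen--Macaulay. This accounts for the pairs in $\Cn(\mathfrak{sl}(r+1))$ which have a cyclic vector. Cases of very small rank were studied by Ngo \cite{Ng} and, in connection with deformation rings, by Funck and Shotton \cite{FS}. Ginzburg \cite{Gi} proved that the normalised isospectral commuting variety is Gorenstein. Sempliner and Yang \cite{SY} recently proved that the commuting scheme is normal and Cohen--Macaulay. We use these last two theorems.

In Section~2 we deduce the Cohen--Macaulay property from a vanishing theorem for the sign component of a Koszul complex. The vanishing theorem is proved in Section~3. There we identify this sign component with the Langlands transform of the constant sheaf on the semistable bundles over an elliptic curve, extended by zero. The constant sheaf on the stack of all bundles has zero transform, and the two sheaves differ only in codimension at least $r+1$. An exactness theorem of F\ae rgeman and Raskin \cite{FR} finishes the argument. Section~4 contains the formula for $[\fN(\g)]$ and the applications.

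The idea of studying commuting schemes by Langlands duality in genus one is due to Li, Nadler and Yun \cite{LNY}. The idea of obtaining Cohen--Macaulay sheaves by combining duality with the exactness of a Langlands functor appears, for the local correspondence, in \cite{Z} and \cite{SY}.

\section{\bf The Koszul complex}

\no{2.1} Fix a Borel subgroup $B$ and a maximal torus $T\subset B$, with Lie algebras $\fb$ and $\ft$. Put
$$A=\CC[\fC],\qquad U=(\ft\times\ft)^*,\qquad R=\CC[\ft\times\ft],\qquad\m=UR.$$
By \cite[Theorem~1.2]{SY}, the commuting scheme is normal and Cohen--Macaulay. Thus it coincides with $\fC$, which is irreducible of dimension $n+r$. Let $\omega$ be the canonical module of $A$.

The isospectral commuting variety consists of the points $(x,y,\xi,\eta)$ of $\fC\times\ft\times\ft$ such that every $G$-invariant function on $\fC$ takes the same value at $(x,y)$ and at $(\xi,\eta)$. Its open part where $\xi$ is regular is the smooth variety $G/T\times\ft_{\rm reg}\times\ft$. Let $\fX$ be its normalisation and $M=\CC[\fX]$. This is a domain containing $A$ and $R$, on which $G\times W$ acts. As $\fC$ is normal, the results of \cite{Gi} which we need read as follows.

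\begin{itemize}
\item[(G1)] $M$ is Cohen--Macaulay and finite over $A$, with $M^W=A$ and $M^G=R$. There is a $W$-equivariant isomorphism of $M$-modules $\Hom_A(M,\omega)\cong M\otimes\sgn$; see \cite[\S\S1.3, 1.5, 1.6]{Gi}.

\item[(G2)] There is an isomorphism $z\mapsto\zeta$ from $\cZ$ onto $(\ft\otimes M)^W$. At a general point $g\cdot(\xi,\eta,\xi,\eta)$ of $\fX$, the value of $\zeta$ is $(\Ad g)^{-1}z(g\cdot(\xi,\eta))$; see \cite[\S1.6]{Gi}.

\item[(G3)] Regard the commutator as a section of the vector bundle with fibre $[\fb,\fb]$ on $G\times_B(\fb\times\fb)$, and let $\mathcal A$ be its Koszul complex. The hypercohomology of $\mathcal A$ is concentrated in degree $0$. There it is isomorphic to $M$ as a $G$-equivariant module over $\CC[\g\times\g]\otimes R$; see \cite[\S\S1.4, 3, 4]{Gi}.
\end{itemize}

The pairs $(x,y)\in\fC$ with $x\in\N$ form a finite union of varieties $\Lambda(e)$. In particular,
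\begin{equation}\label{dim}
\dim\Cn(\g)\le n.
\end{equation}

\begin{lemma}\label{ring}
We have $\CC[\fN(\g)]=(M/\m M)^W$, and the underlying variety of $\fN(\g)$ is $\Cn(\g)$.
\end{lemma}

\begin{proof}
Taking $W$-invariants is exact, so $(M/\m M)^W$ is the quotient of $A$ by the image of $(U\otimes M)^W$. Identify $U$ with $\ft\oplus\ft$ by the Killing form. The image is then spanned by the functions $\langle\xi,\zeta\rangle$ and $\langle\eta,\zeta\rangle$ with $\zeta\in(\ft\otimes M)^W$. By (G2) these are the equations of $\fN(\g)$.

The zero set of $\m M\cap A$ is the image of $\{\xi=\eta=0\}$ under the finite map $\fX\to\fC$. It consists of the pairs on which all homogeneous invariants of positive degree vanish, and these are the nilpotent pairs.
\end{proof}

\no{2.2} Let $K_\bullet=\wedge^\bullet U\otimes M$ be the Koszul complex of $U\subset M$. It is $W$-equivariant, and $H_i(K)=\Tor^R_i(M,\CC)$, where $\CC=R/\m$. A superscript $\sgn$ will denote the sign-isotypic component. The next result is proved in Section~3.

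\begin{thm}\label{van}
We have $\Tor_i^R(M,\CC)^{\sgn}=0$ for all $i<r$.
\end{thm}

\no{2.3} Granting this, we prove the first part of the main theorem.

\begin{thm}\label{cm}
The complex $K_\bullet^W$ is a resolution of $\CC[\fN(\g)]$. The scheme $\fN(\g)$ is Cohen--Macaulay of pure dimension $n$, with canonical module $\Omega=H_r(K)^{\sgn}$.
\end{thm}

\begin{proof}
(1) By \eqref{dim}, the ideal $\m M$ has height at least $r$. Since $M$ is Cohen--Macaulay and $\dim U=2r$, we get $H_i(K)=0$ for $i>r$. Together with Theorem~\ref{van}, this shows that $K^{\sgn}_\bullet$ has homology in degree $r$ only.

(2) Put $\mathbb D={\rm R}\!\Hom_A(-,\omega)$. Each $K_i^W$ is a direct summand of a sum of copies of $M$. So it is maximal Cohen--Macaulay over $A$, and $\mathbb D(K^W)$ can be computed term by term. The group $W$ acts trivially on $\wedge^{2r}U$. Hence (G1) and the self-duality of the Koszul complex give an isomorphism of complexes
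$$\Hom_A(K_\bullet,\omega)\cong K_{2r-\bullet}\otimes\sgn.$$
Taking invariants and using part~1, we find $\mathbb D(K^W)\cong\Omega[-r]$.

(3) By biduality, $H_i(K^W)\cong\Ext^{r-i}_A(\Omega,\omega)$. The support of $\Omega$ lies in $\Cn(\g)$ and so has codimension at least $r$. Therefore $H_i(K^W)=0$ for $i>0$. By Lemma~\ref{ring}, $K^W$ resolves $\CC[\fN(\g)]$.

Part~2 now says that $\Ext^j_A(\CC[\fN(\g)],\omega)$ is zero for $j\ne r$ and equals $\Omega$ for $j=r$. By local duality, the local ring of $\fN(\g)$ at any closed point has both depth and dimension equal to $n$.
\end{proof}

\section{\bf The vanishing theorem}

\no{3.1} The construction of $M$ is compatible with products. By the K\"unneth formula we may assume in this section that $\g$ is simple.

Let $\check G$ be the Langlands dual group of $G$. It is simply connected. Let $\check T\subset\check B$ be a maximal torus and a Borel subgroup of $\check G$. Let $X$ be a complex elliptic curve with origin $o$, and take $\mathcal O_X$ as a square root of its canonical bundle. The stack $\Bun$ of $\check G$-bundles on $X$ is smooth of dimension $0$. Let $j\colon\Bun^{\rm ss}\to\Bun$ be the inclusion of the open substack of semistable bundles, and $\Bun^{\rm u}$ its complement.

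The next estimate is known from \cite{FM} and \cite{HS}. We include its short proof.

\begin{lemma}\label{codim}
The substack $\Bun^{\rm u}$ has codimension at least $r+1$.
\end{lemma}

\begin{proof}
An unstable bundle has a reduction $\mathcal P$ to a standard maximal parabolic subgroup $\check P$ with $\deg({\rm ad}\,\mathcal P)>0$. By the Riemann--Roch theorem, the stack $\Bun_{\check P}$ of $\check P$-bundles has dimension $-\deg({\rm ad}\,\mathcal P)$ at $\mathcal P$. Since $\Bun_{\check P}\to\Bun$ is representable, it suffices to show that $\deg({\rm ad}\,\mathcal P)\ge r+1$.

Let $\alpha$ be the simple root of $\check G$ defining $\check P$, and $\Phi'$ the set of positive roots of the Levi subgroup. Let $\chi$ be the sum of the positive roots outside $\Phi'$. As $\check G$ is simply connected, $\pi_1(\check P)$ is generated by $\alpha^\vee$. So $\deg({\rm ad}\,\mathcal P)$ is a positive multiple of
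$$\chi(\alpha^\vee)=2-\sum_{\beta\in\Phi'}\beta(\alpha^\vee).$$
Here every $\beta(\alpha^\vee)$ is nonpositive. For each simple root $\gamma\ne\alpha$, add up the simple roots on the path from $\gamma$ to $\alpha$ in the Dynkin diagram, omitting $\alpha$. This produces $r-1$ distinct roots $\beta\in\Phi'$ with $\beta(\alpha^\vee)<0$. Hence $\chi(\alpha^\vee)\ge r+1$.
\end{proof}

\no{3.2} We now collect the facts we need about the Langlands functor. We work with $\mathcal D$-modules, and use the language of constructible sheaves for the regular holonomic ones. The $t$-structure is the perverse one. Thus a local system on a smooth stack of dimension $0$ is perverse.

Let $\Shv$ be the category of complexes on $\Bun$ whose singular support consists of nilpotent Higgs fields. It is closed under cones, direct summands and perverse truncation. For an algebraic group $H$, let $\LS_H$ be the derived stack of de Rham $H$-local systems on $X$. Let $\mathbb L$ be the enhanced Whittaker coefficient functor of \cite[\S1.2]{FR}, also called the coarse Langlands functor. It takes $\mathcal D$-modules on $\Bun$ to quasi-coherent complexes on $\LS_G$.

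A finite dimensional $G$-module $V$ defines a vector bundle $V_o$ on $\LS_G$, by taking the fibre at $o$. Put
$$\Phi_V(\cF)={\rm R}\Gamma\big(\LS_G,\,V_o\otimes\mathbb L(\cF)\big).$$
This is the first Whittaker coefficient of the Hecke transform of $\cF$ by $V$ at $o$. We write $\Phi_1$ when $V$ is trivial. The following are proved in \cite{FR}; see \S\S1.2--1.6 and Theorem~8.3.0.1 there.

\begin{itemize}
\item[(L1)] Each $\Phi_V$ is $t$-exact on $\Shv$.

\item[(L2)] The functor $\mathbb L$ kills the objects of $\Shv$ whose singular support consists of irregular Higgs fields. In particular, it kills the constant sheaf $\CC_{\Bun}$.

\item[(L3)] Let $\cF\in\Shv$ be constructible. The Euler characteristic of $\Phi_1(\cF)$ is the multiplicity of ${\rm CC}(\cF)$ at the Kostant point. On our curve this point is the trivial bundle with a constant regular nilpotent Higgs field.
\end{itemize}

By its definition, $\Phi_1(\cF)$ depends only on the pull-back of $\cF$ to the stack of bundles for the unipotent radical of $\check B$. These induce semistable $\check G$-bundles. So $\Phi_1(\cF)$ depends only on $j^*\cF$.

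Consider the components of degree zero, all of dimension $0$, in the diagram
$$\Bun^0_{\check T}\xleftarrow{\ q\ }\Bun^0_{\check B}\xrightarrow{\ p\ }\Bun^{\rm ss}.$$
By \cite{BN}, the map $p$ is proper and small. Over the regular semisimple bundles it is a Galois covering with group $W$, and there $q$ is $W$-equivariant.

The stack $\Bun^0_{\check T}$ is a gerbe over an abelian variety whose first homology is $\ft^*\otimes H_1(X,\CC)$. A choice of basis in $H_1(X,\CC)$ identifies this space with $U$. Let $\mathcal R$ be the category of finite dimensional $R$-modules killed by a power of $\m$. Each $L\in\mathcal R$ then defines a unipotent local system $\mathcal L_L$ on $\Bun^0_{\check T}$. Its Eisenstein series is
$$\Eis(L)=j_!\,p_*\,q^*\mathcal L_L.$$

On the other side we have maps $\LS_T\xleftarrow{q'}\LS_B\xrightarrow{p'}\LS_G$. The formal neighbourhood of the trivial local system in the classical stack underlying $\LS_T$ is that of the origin in $(\ft\times\ft)/T$. We view $L$ as a coherent sheaf on it with trivial action of $T$. Up to shift, this is the Fourier--Mukai transform of $\mathcal L_L$. We use the following case of the compatibility of $\mathbb L$ with Eisenstein series; see \cite[Theorem~14.2.2]{GLC} and \cite[\S1.4]{GR}.

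\begin{itemize}
\item[(L4)] Each $\Eis(L)$ lies in $\Shv$. There are an integer $c$ and isomorphisms $\mathbb L(\Eis(L))\cong p'_*\,q'^*L\,[c]$ which are functorial in $L$ and compatible with exact triangles.
\end{itemize}

Other conventions twist $L$ by $-1$ or by the longest element of $W$. This makes no difference below.

For a $G$-module $V$ put $M_V=(V\otimes M)^G$. By (G1) this is a finitely generated $R$-module. Let $\Psi(\cF)$ be the pull-back of $\mathbb L(\cF)$ to the space of $G$-local systems trivialised at $o$.

\begin{prop}\label{spec}
The cohomology sheaves of $\Psi(\Eis(L))$ are naturally $G$-equivariant $A$-modules. There are isomorphisms of $\delta$-functors on $\mathcal R$,
$$H^{-i}\Psi(\Eis(L))\cong\Tor_i^R(M,L),\qquad H^{-i}\Phi_V(\Eis(L))\cong\Tor_i^R(M_V,L).$$
\end{prop}

\begin{proof}
(1) Let $H$ be one of $G,B,T$, with Lie algebra $\mathfrak h$. Let $\fC^{\rm der}(\mathfrak h)$ be the derived zero fibre of the bracket $\mathfrak h\times\mathfrak h\to\mathfrak h$. We recall why the completion of $\LS_H$ along the unipotent local systems is the completion of $\fC^{\rm der}(\mathfrak h)/H$ along the nilpotent pairs, functorially in $H$.

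By \cite[\S\S1.4, 4.1]{AG}, the first completion classifies families of right $t$-exact tensor functors from ${\rm Rep}\,H$ to the category of complexes on $X$ with ind-unipotent cohomology. Since $X$ is a $K(\mathbb Z^2,1)$, taking logarithms of monodromy identifies this tensor category with that of the complexes of modules over the abelian Lie algebra $\CC^2$ which have locally nilpotent cohomology. The stack $\fC^{\rm der}(\mathfrak h)/H$ classifies the same kind of functors with values in arbitrary complexes of $\CC^2$-modules. Imposing local nilpotence amounts to completing along the nilpotent pairs.

(2) By (L4), the cohomology sheaves of $\Psi(\Eis(L))$ are coherent and supported on the unipotent locus. By part~1 they are therefore $G$-equivariant $A$-modules supported on the affine variety $\Cn(\g)$. In particular,
$$H^{-i}\Phi_V(\Eis(L))=\big(V\otimes H^{-i}\Psi(\Eis(L))\big)^G.$$
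The derived fibre product of $\fC^{\rm der}(\fb)$ and $\ft\times\ft$ over $\fC^{\rm der}(\ft)$ is the derived zero fibre of the bracket $\fb\times\fb\to[\fb,\fb]$. So base change, the projection formula and (G3) give
$$\Psi(\Eis(L))\cong{\rm R}\Gamma(\mathcal A)\otimes_R^{\rm L}L\,[c]\cong M\otimes_R^{\rm L}L\,[c].$$

(3) It remains to show that $c=0$. Since $M^G=R$, part~2 gives $\Phi_1(\Eis(\CC))=\CC[c]$. The complex $j^*\Eis(\CC)=p_*\CC$ is perverse, as $p$ is small. So $\Eis(\CC)$ and its zeroth perverse cohomology have the same restriction to $\Bun^{\rm ss}$, and hence the same image under $\Phi_1$. Now (L1) forces $c=0$.
\end{proof}

\no{3.3} The Weyl group acts on $p_*\CC$ by the usual Springer construction, and the invariant part is the constant sheaf. We must compare this action with the action of $W$ on $M$.

\begin{prop}\label{sign}
For every $V$ and every $i$,
$$H^{-i}\Phi_V(j_!\,\CC_{\Bun^{\rm ss}})\cong\Tor_i^R(M_V,\CC)^{\sgn}.$$
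\end{prop}

\begin{proof}
(1) Since $p$ is small, $L\mapsto p_*q^*\mathcal L_L$ is an exact functor to perverse sheaves. Each of its values is the intermediate extension of its restriction to the regular semisimple locus. For $w\in W$, let $wL$ denote the twist of $L$ by $w$. Deck transformations then give isomorphisms $\Eis(L)\to\Eis(wL)$. They are natural in $L$, compatible with short exact sequences, and multiplicative in $w$. By Proposition~\ref{spec} they induce isomorphisms of $\delta$-functors
$$\theta_w\colon\Tor_\bullet^R(M,L)\longrightarrow\Tor_\bullet^R(M,wL)$$
with values in $G$-equivariant $A$-modules. The action of $w$ on $M$ gives another such isomorphism $\gamma_w$. Put $u=\gamma_w^{-1}\theta_w$.

(2) Let $\hat R$ be the $\m$-adic completion of $R$. We claim that $u$ is multiplication by an element of $\hat R$.

By naturality, $u$ is $R$-linear. Apply it to $\Tor_0^R(M,R/\m^k)$ and pass to the limit over $k$ in each $G$-isotypic component. We obtain a $G$-equivariant $A\otimes\hat R$-linear automorphism $\hat u$ of $\hat M=M\otimes_R\hat R$. Put $f=\hat u(1)$, an element of $\hat M^G=\hat R$. Then $\hat u-f$ kills the image of $A\otimes\hat R$.

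Let $\delta\in R$ be the discriminant of $\xi$. The isospectral commuting variety is smooth where $\delta\neq0$, so $A\otimes\hat R\to\hat M$ becomes surjective on inverting $\delta$. Also, $\delta$ is not a zero divisor in $\hat M$, because $M$ is a domain and $\hat R$ is flat over $R$. Hence $\hat u=f$. It follows that $u=f$ on $\Tor^R_0(M,L)$ for all $L\in\mathcal R$.

Now fix $V$, $L$ and $i>0$. By the Artin--Rees lemma, the inverse system $\{\Tor^R_i(M_V,R/\m^k)\}_k$ is pro-zero. So there is an exact sequence
$$0\to L'\to(R/\m^k)^{\oplus a}\to L\to0$$
whose connecting map $\Tor^R_i(M_V,L)\to\Tor^R_{i-1}(M_V,L')$ is injective. The claim follows by induction on $i$.

(3) Take $L=\CC$. Both $\theta$ and $\gamma$ are then actions of $W$ on $\Tor^R_\bullet(M,\CC)$, and by part~2 they differ by scalars. Thus $\theta_w=\varepsilon(w)\gamma_w$ for a linear character $\varepsilon$ of $W$.

Let $s$ be a simple reflection and $\check P\supset\check B$ the corresponding parabolic subgroup of semisimple rank one. The map $p$ factors through the proper small map $p_s$ from the stack of semistable $\check P$-bundles of degree zero to $\Bun^{\rm ss}$. The $s$-invariant part of $p_*\CC$ is $p_{s*}\CC$. A Higgs field in the singular support of $p_{s*}\CC$ is killed by the codifferential of $p_s$ at some point. So it takes values in the nilradical of ${\rm Lie}\,\check P$ for some $\check P$-reduction, and it is not regular. By (L3), the Euler characteristic of $\Phi_1(j_!\,p_{s*}\CC)$ is zero.

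On the other hand, this complex is the $\theta_s$-invariant part of $\Phi_1(\Eis(\CC))=R/\m$, a line on which $\gamma_s$ acts trivially. Hence $\varepsilon(s)=-1$, and so $\varepsilon=\sgn$.

Finally, $j_!\,\CC_{\Bun^{\rm ss}}$ is the $W$-invariant part of $\Eis(\CC)$. So $H^{-i}\Phi_V(j_!\,\CC_{\Bun^{\rm ss}})$ is the $\theta$-invariant part of $\Tor_i^R(M_V,\CC)$, which is the sign component for $\gamma$.
\end{proof}

\no{3.4} {\it Proof of Theorem~\ref{van}.} Consider the exact triangle
$$j_!\,\CC_{\Bun^{\rm ss}}\longrightarrow\CC_{\Bun}\longrightarrow\CC_{\Bun^{\rm u}}\xrightarrow{\ +1\ }.$$
The first term is a direct summand of $\Eis(\CC)$. Hence all three terms lie in $\Shv$. By Lemma~\ref{codim}, the sheaf $\CC_{\Bun^{\rm u}}$ lies in perverse degrees $\le-r-1$. By (L1), the complex $\Phi_V(\CC_{\Bun^{\rm u}})$ lies in degrees $\le-r-1$ too. By (L2),
$$\Phi_V(j_!\,\CC_{\Bun^{\rm ss}})\cong\Phi_V(\CC_{\Bun^{\rm u}})[-1],$$
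so this complex lies in degrees $\le-r$. Proposition~\ref{sign} now gives $\Tor_i^R(M_V,\CC)^{\sgn}=0$ for $i<r$. Since $V$ is arbitrary, the theorem follows. \qed

\section{\bf Applications and concluding remarks}

\no{4.1} Let $M_0$ be the quotient of $M$ by the $r$ coordinates of $\xi$. It is supported on the pairs with $x\in\N$, so it has dimension $n$. These coordinates therefore form a regular sequence, and $M_0$ is Cohen--Macaulay. Put $S_i=(\wedge^i\ft\otimes M_0)^W$, and identify $\g\times\g$ with $T^*\g$. The next result completes the proof of the main theorem.

\begin{thm}\label{res}
There is an exact sequence
$$0\to S_r\to\cdots\to S_1\to S_0\to\CC[\fN(\g)]\to0.$$
Each $S_i$ is the associated graded module of a good filtration on $\IC(\wedge^i\ft)$. Consequently $[\fN(\g)]=\sum_i(-1)^i\,{\rm CC}(\IC(\wedge^i\ft))$.
\end{thm}

\begin{proof}
The complex $K_\bullet$ is $W$-equivariantly quasi-isomorphic to the Koszul complex of the coordinates of $\eta$ on $M_0$. So the exact sequence comes from Theorem~\ref{cm}.

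By \cite[\S\S1.3, 1.4]{Gi}, $M$ is $W$-equivariantly isomorphic to the associated graded module of the Harish-Chandra $\mathcal D$-module $\mathcal M$ on $\g\times\ft$, for its Hodge filtration. The coordinates of $\xi$ form a regular sequence on $M$. Hence $M_0$ is the associated graded module of the restriction of $\mathcal M$ to $\g\times\{0\}$.

By \cite{HK}, the module $\mathcal M$ is simple and is the direct image of the structure sheaf under $G\times_B\fb\to\g\times\ft$. Its restriction is therefore the Springer module $\bigoplus_EE\otimes\IC(E)$. As $\mathcal M$ is simple, the action of $W$ is the Springer action up to a linear character. This character is trivial. Indeed, the generator $1$ of $\CC[\fN(\g)]$ is nonzero along $\Lambda(e)$ for $e$ regular, so the $W$-invariant summand is the one attached to the regular orbit.
\end{proof}

\no{4.2} By Theorem~\ref{cm}, every component of $\Cn(\g)$ has dimension $n$ and so equals some $\Lambda(e)$. Now $\Lambda(e)\subseteq\Cn(\g)$ if and only if $\z(e)\subset\N$, that is, if and only if $e$ is distinguished. This recovers the theorem of \cite{P} over $\CC$.

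Let $m_e(E)$ be the multiplicity of $\Lambda(e)$ in ${\rm CC}(\IC(E))$. By Theorem~\ref{res}, the multiplicity of $\fN(\g)$ along $\Lambda(e)$ is
$$m_e=\sum_{i=0}^r(-1)^i\,m_e(\wedge^i\ft).$$
In particular, this alternating sum is positive if $e$ is distinguished and zero otherwise.

\begin{cor}
Let $\g$ be simple, and let $e$ be a distinguished nilpotent element which is regular or subregular. Then $m_e=1$. In types ${\rm A}_r$, ${\rm B}_2$, ${\rm B}_3$, ${\rm C}_3$, ${\rm C}_4$, ${\rm D}_4$, ${\rm D}_5$ and ${\rm G}_2$, the scheme $\fN(\g)$ is reduced and the variety $\Cn(\g)$ is Cohen--Macaulay.
\end{cor}

\begin{proof}
For $e$ regular, only $i=0$ contributes, and $m_e=1$.

Let $e$ be subregular. Then $\g$ is not of type $\rm A$ or $\rm B$. By \cite{Sl}, a transverse slice to the orbit of $e$ in $\N$ is a Kleinian surface $\Sigma\subset\CC^3$ of type $\rm D$ or $\rm E$. Its exceptional curve, the Springer fibre of $e$, has at most $r+2$ components.

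The module $\ft$ corresponds to the trivial local system on the orbit of $e$, so $m_e(\ft)=1$. Any other Springer representation attached to this orbit has dimension at most $2$. For $2\le i<r$ the irreducible module $\wedge^i\ft$ has dimension at least $3$, while $\wedge^r\ft$ is attached to the zero orbit. Thus $m_e(\wedge^i\ft)=0$ for $i\ge2$.

Since $\Sigma$ is a quotient singularity, its intersection complex is $\CC_\Sigma[2]$. So $m_e(\wedge^0\ft)$ is the dimension of the space of vanishing cycles of a general linear function on $\Sigma$. This is the Milnor number of a general plane section of $\Sigma$ through the singular point. In types $\rm D$ and $\rm E$ such a section is an ordinary cusp. Hence $m_e=2-1=1$.

In the listed types, every distinguished nilpotent element is regular or subregular. So $\fN(\g)$ is generically reduced. Being Cohen--Macaulay, it is reduced.
\end{proof}

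\no{4.3} Let $\mathfrak F$ be the scheme-theoretic fibre of $\fC\to\fC/\!\!/G$ through the origin. The homogeneous invariants of positive degree lie in $\m$, so $\fN(\g)\subseteq\mathfrak F$ by Lemma~\ref{ring}.

\begin{prop}
Let $\g$ be $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$. Then $\fN(\g)$ is obtained from $\mathfrak F$ by removing its embedded components. For $\g=\mathfrak{so}(9)$, both schemes are nonreduced along an irreducible component.
\end{prop}

\begin{proof}
(1) Call a point $(x,y)\in\Cn(\g)$ {\it cyclic} if $V$ is a cyclic $\CC[x,y]$-module. This is an open condition. The projections to $\g$ of the monomials $x^ay^b$ define $G$-equivariant elements of $\cZ$. At a cyclic point their values span the centraliser of the pair. Choose some whose values form a basis. They remain independent nearby, and the centraliser of a general point of $\fC$ has dimension $r$. So there are $r$ of them, and they generate $\cZ$ near the given point. The corresponding equations of $\fN(\g)$ are $G$-invariant. Hence $\fN(\g)=\mathfrak F$ near every cyclic point.

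(2) Each component $\Lambda(e)$ of $\Cn(\g)$ contains a cyclic point. For $\mathfrak{sl}(V)$ take $(e,0)$. In the other cases $V$ is an orthogonal sum of Jordan blocks $V_1,\ldots,V_k$ for $e$, of strictly decreasing sizes. Choose generators $v_i$ of $V_i$, and put $v_{k+1}=0$. Let $\varphi$ be the endomorphism commuting with $e$ such that $\varphi(v_i)=v_{i+1}$. Its adjoint $\varphi^*$ commutes with $e$ and maps $V_{i+1}$ into $eV_i$. Therefore $y=\varphi-\varphi^*$ lies in $\z(e)$, and $y(v_i)\equiv v_{i+1}$ modulo $eV$. So $v_1$ is a cyclic vector for $(e,y)$.

Thus $\fN(\g)$ and $\mathfrak F$ agree on a dense open set. The first statement follows, as $\fN(\g)$ has no embedded components.

(3) Let $f_1,f_2\in\CC[s,t]$ be coprime cubic forms. The algebra $V=\CC[s,t]/(f_1,f_2)$ is Gorenstein, with Hilbert function $(1,2,3,2,1)$. Let $\tau$ be the projection onto its component of degree $4$. The form
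$$(a,b)\longmapsto\tau\big(a(-s,-t)\,b(s,t)\big)$$
is symmetric and nondegenerate. Multiplication by $s$ and $t$ defines a cyclic pair $(x,y)$ in $\mathfrak{so}(9)$. By part~1 its orbit has dimension $n-4$. The pencils of cubics form a $4$-dimensional family, and different pencils give nonconjugate pairs. So these orbits fill a dense subset of a component of $\Cn(\g)$.

Near such a pair, $\fN(\g)$ is cut out of $\fC$ by the functions $\tr h(x,y)$, where $h$ is a form of positive even degree. The differential of this function is
$$(x',y')\longmapsto\tr\big(h_s(x,y)\,x'+h_t(x,y)\,y'\big).$$
Suppose $\deg h\ge4$. The derivation $h_t\partial_s-h_s\partial_t$ raises degrees by at least $2$, so it preserves $(f_1,f_2)$. It induces an operator $D$ on $V$ with $[D,x]=h_t(x,y)$ and $[D,y]=-h_s(x,y)$. The differential then equals $\tr\big(D\,([x',y]+[x,y'])\big)$, which vanishes on the tangent space to $\fC$.

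Only the three quadratic equations remain. So the tangent space to $\fN(\g)$ at each of our pairs has dimension at least $(n+4)-3>n$. This proves the second statement.
\end{proof}

\no{4.4} The completed local rings of $\fN(\g)$ are Cohen--Macaulay. Hartshorne's connectedness theorem \cite{Har} therefore gives a statement which involves no scheme structure.

\begin{cor}
The formal neighbourhood of any point of $\Cn(\g)$ stays connected after removing a closed subset of codimension at least $2$. In particular, any two irreducible components through a point are joined by a chain of components through that point in which consecutive members meet in codimension $1$.
\end{cor}

\noindent{\bf Remark.} The exponential map carries all these results over to the variety of commuting pairs of unipotent elements of $G$. Two questions are left open. We do not know whether the reduced variety $\Cn(\g)$ is Cohen--Macaulay when $\fN(\g)$ is not reduced. Also, our argument is confined to characteristic $0$, whereas the equidimensionality theorem of \cite{P} holds in every good characteristic.

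\end{document}
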